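\documentclass[11pt]{amsart}

\usepackage{amsfonts,amssymb,amsmath,mathtools,amsthm}
\usepackage[margin=1.2in]{geometry}
\usepackage{hyperref}
\allowdisplaybreaks

\newtheorem{prop}{Proposition}
\newtheorem{theo}[prop]{Theorem}
\newtheorem{lemm}[prop]{Lemma}
\newtheorem{coro}[prop]{Corollary}
\newtheorem{conj}[prop]{Conjecture}
\theoremstyle{definition}
\newtheorem{rema}[prop]{Remark}

\newcommand{\RR}{\mathbb{R}}
\DeclareMathOperator{\Vol}{Vol}
\DeclareMathOperator{\Scal}{scal}
\DeclareMathOperator{\sys}{sys}
\DeclareMathOperator{\sn}{sn}

\title{Macroscopic scalar curvature bounds in all dimensions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove the generalized Geroch conjecture in every dimension up to a factor of $14$ in the volume, and we prove its Gaussian average with the sharp constant. We also prove the conjecture itself, and its hyperbolic counterpart, in the conformal class of a constant curvature metric.
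\end{abstract}

\maketitle

\section*{AI usage statement}
The proofs and the text of this note were produced by an AI system. They have not been checked by a human.

\section{Introduction}

Let $\omega_n$ be the volume of the unit ball in $\RR^n$. The following macroscopic form of Geroch's conjecture goes back to Gromov \cite{Gromov1986}; see Guth \cite{Guth2010}.

\begin{conj}[Generalized Geroch conjecture]\label{conj:torus}
For every metric on the $n$-torus and every $r>0$, the universal cover contains a ball of radius $r$ and volume at least $\omega_nr^n$.
\end{conj}

Its hyperbolic counterpart is due to Guth \cite{Guth2011}.

\begin{conj}\label{conj:hyp}
If $(M^n,g_0)$ is closed and hyperbolic and $\Vol_g(M)<\Vol_{g_0}(M)$, then for every $r>0$ some ball of radius $r$ in $(\tilde M,\tilde g)$ has larger volume than a ball of radius $r$ in $\mathbb H^n$.
\end{conj}

Chodosh and Vikman \cite{CV} proved both conjectures for $n=2$, using uniformization. In higher dimensions, the limit $r\to0$ of Conjecture~\ref{conj:torus} is the theorem of Schoen--Yau and Gromov--Lawson that tori have no metric of positive scalar curvature \cite{SY,GL}, and the limit $r\to\infty$ is a theorem of Burago--Ivanov \cite{BI}. At a fixed radius there are non-sharp bounds \cite{Guth2010a,Guth2011,Pap}. The best one we know is $2r^n/n!$, which follows from Nabutovsky's theorem \cite[Theorem 1.1]{Nab} applied to large finite covers. It misses the conjectured value by a factor $n^{n/2+o(n)}$. For recent work related to Conjecture~\ref{conj:hyp}, see \cite{Zhang,KS}.

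In this note we replace the factor $n^{n/2+o(n)}$ by an absolute constant, and we remove it altogether after averaging over $r$. Call an oriented Riemannian $n$-manifold \emph{hyper-Euclidean} if it has a smooth proper map to $\RR^n$ with bounded differential and nonzero degree. The universal cover of a torus is hyper-Euclidean for every metric on the torus. More generally, if a closed oriented manifold maps with nonzero degree to a closed oriented manifold of nonpositive curvature, then it has a hyper-Euclidean regular cover for every metric.

\begin{theo}\label{theo:balls}
Let $M$ be a closed Riemannian manifold of dimension $n\geq2$, and let $X$ be a connected regular Riemannian cover of $M$ which is hyper-Euclidean. Then, for every $r>0$,
\[
\max_{x\in X}\Vol(B(x,r))\geq\tfrac1{14}\,\omega_nr^n .
\]
\end{theo}

\begin{theo}\label{theo:gauss}
Let $X$ be as in Theorem~\ref{theo:balls}. Then, for every $\tau>0$,
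\begin{equation}\label{eq:gauss}
\max_{x\in X}\int_X e^{-d(x,y)^2/4\tau}\,dy\geq(4\pi\tau)^{n/2}.
\end{equation}
Equality holds for flat tori.
\end{theo}

For $n=3$ the constant $\frac1{14}$ can be replaced by $\frac1{10}$ (Remark~\ref{rema:three}), so the bound $2r^n/n!$ is improved in every dimension $n\ge3$. The integral in \eqref{eq:gauss} equals
\[
\int_0^\infty\Vol(B(x,r))\,\frac r{2\tau}\,e^{-r^2/4\tau}\,dr,
\]
so Theorem~\ref{theo:gauss} is Conjecture~\ref{conj:torus}, with the sharp constant, averaged over the radius. As $\tau\to\infty$ it gives the inequality of Burago--Ivanov. As $\tau\to0$ the integral is $(4\pi\tau)^{n/2}(1-\frac\tau3\Scal(x)+O(\tau^2))$, so it gives Geroch's conjecture in all dimensions. Our proof uses neither spinors nor the regularity theory of minimal hypersurfaces.

An open ball in $X$ whose radius is half the systole of $M$ projects injectively to $M$. Hence Theorem~\ref{theo:balls} has the following consequence.

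\begin{coro}
For $M$ as in Theorem~\ref{theo:balls}, and in particular for every Riemannian torus,
\[
\sys(M)\leq2\,(14/\omega_n)^{1/n}\Vol(M)^{1/n}=(1+o(1))\sqrt{2n/\pi e}\,\Vol(M)^{1/n}.
\]
\end{coro}

The constant in \cite{Nab}, which applies to all essential manifolds, is linear in $n$, and the order $\sqrt n$ is stated there as the expected one. By the Minkowski--Hlawka theorem, flat tori show that our constant is optimal up to a factor $2+o(1)$.

Finally, the argument of \cite{CV} extends to conformal classes in any dimension. The next theorem contains both theorems of that paper.

\begin{theo}\label{theo:conformal}
Let $(M^n,g_0)$, $n\ge2$, be a closed flat or hyperbolic manifold, and let $g=u^2g_0$. In the hyperbolic case assume $\Vol_g(M)\leq\Vol_{g_0}(M)$. Then, for every $r>0$, the largest volume of a ball of radius $r$ in $(\tilde M,\tilde g)$ is at least the volume of a ball of radius $r$ in $\RR^n$, respectively $\mathbb H^n$. Equality holds for a given $r$ if and only if $u$ is constant, respectively $u\equiv1$.
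\end{theo}

We do not know how to remove the factor $14$. Thus Conjecture~\ref{conj:torus} as stated remains open for general metrics when $n\geq3$, and so does Conjecture~\ref{conj:hyp}.

\subsection{Outline of proof strategies}
The role of uniformization is played by Proposition~\ref{prop:sobolev}. It provides a weight $m$ on $M$ for which $X$ satisfies a Sobolev inequality with the sharp Euclidean constant. We obtain $m$ by duality from a pointwise inequality for finite families of functions $q_j$, and we prove that inequality by induction on the dimension. The hypersurface used in the induction is the zero set of a function $b+\sum\alpha_jq_j$, where the coefficients $\alpha_j$ come from a finite-dimensional minimization problem. Its smoothness is therefore just a matter of Sard's theorem.

To prove Theorem~\ref{theo:balls}, we shrink all balls of radius $r$ simultaneously, at speeds depending on their current weighted volumes, and we keep the relation ``$y$ lies in the domain around $x$'' symmetric. By this symmetry and AM--GM, the total perimeter swept out is bounded above in terms of the initial volumes. The Sobolev inequality bounds it below. Theorem~\ref{theo:gauss} follows by applying Theorem~\ref{theo:balls} to the powers $X^N$, which is possible because the constant does not depend on the dimension.

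\begin{rema}
The induction is modeled on the weighted descent of Schoen--Yau \cite{SY}, which was brought to systolic geometry in \cite{Guth2010a,Pap,Nab}. The vector $v$ below acts as the first eigenfunction of the stability operator. The function $\Theta$ and its use with AM--GM come from Gromov's proof of the isoperimetric inequality by the Knothe map \cite[Appendix I]{MS}. The energy we minimize is akin to the nonlocal perimeters of threshold dynamics \cite{EO}, and the equation of the hypersurface resembles the barycenter equation of \cite{BCG}. Combining a symmetry with $a+a^{-1}\geq2$ is the key step in \cite{CV}.
\end{rema}

\section{Proofs of Theorems~\ref{theo:balls}, \ref{theo:gauss} and \ref{theo:conformal}}

Put $c_k=k\omega_k^{1/k}$ and $\omega_0=1$. Integrals are taken with respect to Riemannian volume unless stated otherwise.

\subsection{The slicing inequality}
We use Jensen's lemma \cite[Lemma A.3]{CIL} in the following form. Let $E$ be a semiconcave function on an open subset of $\RR^N$ with a strict local minimum at $\alpha^*$. Then, in any neighborhood of $\alpha^*$, the points at which $E$ plus some linear function has a local minimum form a set of positive measure.

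\begin{prop}\label{prop:slice}
Let $Y$ be an oriented Riemannian $k$-manifold without boundary, $k\geq1$, not necessarily connected. Let $b=(b_1,\dots,b_k)\colon Y\to\RR^k$ be a smooth proper map of nonzero degree, and let $w>0$ be continuous. Let $q_1,\dots,q_N\in C_c^\infty(Y)$ be nonnegative and not identically zero, with $\sum q_j\leq1$, and put
\[
a_j=\int_Yq_jw,\qquad p_j=\frac{q_jw}{a_j}.
\]
Then at some point of $b^{-1}([-2,2]^k)$ we have
\begin{equation}\label{eq:slice}
\sum_{i}|\nabla b_i|+\sum_j|\nabla q_j|\geq c_k\sum_jq_j\,p_j^{1/k}.
\end{equation}
\end{prop}

\begin{proof}
We argue by induction on $k$. The case $N=0$ is trivial, since $b$ is onto. Fix $\lambda>1$. As $b^{-1}([-2,2]^k)$ is compact, it suffices to prove \eqref{eq:slice} with an extra factor $\lambda^{-2/k}$ on the right.

\emph{Step 1: the hypersurface.} By Sard's theorem and Fubini's theorem, there is $\alpha_0\in(-1,1)$ such that, for almost every $\alpha\in\RR^N$, zero is a regular value of
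\[
f_\alpha=b_k+\alpha_0+\sum_{j=1}^N\alpha_jq_j .
\]
For $s\in[-1,1]$ let
\[
\Theta(s)=\frac{\omega_{k-1}}{\omega_k}\int_0^s(1-t^2)^{(k-1)/2}\,dt,
\]
so that $\Theta(\pm1)=\pm\frac12$, and let $\Phi$ be a primitive of $\Theta$. Let $C$ be the union of the supports of the $q_j$. On $[-1,1]^N$ define
\[
G(\alpha)=\frac12\int_C|f_\alpha|\,w,\qquad E(\alpha)=\lambda\sum_ja_j\Phi(\alpha_j)-G(\alpha).
\]
The function $G$ is convex, so $E$ is semiconcave. Moreover $G$ is $(a_j/2)$-Lipschitz in $\alpha_j$, while the first term of $E$ has $\alpha_j$-derivative $\pm\lambda a_j/2$ at $\alpha_j=\pm1$. Hence $E$ attains its minimum at an interior point $\alpha^*$.

If zero is a regular value of $f_\alpha$, then $G$ is $C^2$ near $\alpha$, with
\[
\partial_jG=\int_{\{f_\alpha>0\}}q_jw-\frac{a_j}2,\qquad
H_{ij}\coloneqq\partial_i\partial_jG=\int_{\{f_\alpha=0\}}\frac{q_iq_jw}{|\nabla f_\alpha|}.
\]
Let $D$ be the diagonal matrix with entries $D_j=a_j\Theta'(\alpha_j)$, which are positive in the open cube. Choose $\varepsilon>0$ with $2\varepsilon<(\lambda^2-\lambda)D_j$ for all $j$ and all $\alpha$ near $\alpha^*$, and apply Jensen's lemma to $E+\varepsilon|\alpha-\alpha^*|^2$. We obtain $\alpha\in(-1,1)^N$ such that zero is a regular value of $f=f_\alpha$ and, as quadratic forms,
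\begin{equation}\label{eq:stable}
0\le H\leq\lambda D+2\varepsilon I<\lambda^2D.
\end{equation}

Let $\Sigma=\{f=0\}$ and $b'=(b_1,\dots,b_{k-1})$. We have $|b_k|\leq2$ on $\Sigma$, so $b'|_\Sigma$ is proper. The map $(b',f)$ is at bounded distance from $b$, so it is proper and has the same degree as $b$. Counting preimages of a regular value $(z,0)$ shows that $b'|_\Sigma$ has nonzero degree. For $k=1$ this means that $\Sigma$ is a nonempty finite set.

\emph{Step 2: the new weight.} The matrix $\lambda^{-2}D^{-1}H$ has nonnegative entries, and its spectral radius is less than one by \eqref{eq:stable}. So the vector
\[
v=\sum_{l\geq0}(\lambda^{-2}D^{-1}H)^l\,(1,\dots,1)^T
\]
has positive entries and satisfies $(Hv)_j<\lambda^2D_jv_j$. On $\Sigma$ put
\[
w'=\Big(v_0+\sum_jv_jq_j\Big)\frac w{|\nabla f|},\qquad a_j'=\int_\Sigma q_jw',\qquad\kappa_j=\sqrt{1-\alpha_j^2}.
\]
If the constant $v_0>0$ is small enough, then
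\begin{equation}\label{eq:aprime}
a_j'\leq\lambda^2D_jv_j=\lambda^2a_jv_j\,\frac{\omega_{k-1}}{\omega_k}\,\kappa_j^{k-1}.
\end{equation}
Let $\nu=\nabla f/|\nabla f|$. On $\Sigma$ we have
\[
\sum_jq_j\frac{v_jw}{w'}\leq|\nabla f|=\partial_\nu b_k+\sum_j\alpha_j\partial_\nu q_j .
\]
Since $\alpha_j\partial_\nu q_j+\kappa_j|\nabla^\Sigma q_j|\leq|\nabla q_j|$, it follows that on $\Sigma$
\begin{equation}\label{eq:split}
|\nabla b_k|+\sum_j|\nabla q_j|\geq\sum_jq_j\frac{v_jw}{w'}+\sum_j\kappa_j|\nabla^\Sigma q_j|.
\end{equation}

\emph{Step 3: the induction.} Discard the indices $j$ for which $q_j$ vanishes on $\Sigma$, as they contribute nothing to the right sides of \eqref{eq:slice} and \eqref{eq:split} there. For the others put $p_j'=q_jw'/a_j'$. By \eqref{eq:aprime},
\begin{equation}\label{eq:product}
\frac{v_jw}{w'}\cdot\omega_{k-1}\kappa_j^{k-1}p_j'\geq\lambda^{-2}\omega_kp_j .
\end{equation}
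If $k=1$, then $\Sigma$ carries the counting measure and $p_j'\leq1$. So \eqref{eq:split} and \eqref{eq:product} give the claim at any point of $\Sigma$.

If $k\geq2$, apply the inductive hypothesis to $\Sigma$, $b'$, $w'$ and the functions $\kappa_jq_j$. It gives a point of $\Sigma\cap b^{-1}([-2,2]^k)$ at which
\[
\sum_{i<k}|\nabla b_i|+\sum_j\kappa_j|\nabla^\Sigma q_j|\geq(k-1)\sum_jq_j\big(\omega_{k-1}\kappa_j^{k-1}p_j'\big)^{1/(k-1)}.
\]
Combine this with \eqref{eq:split}. At that point the left side of \eqref{eq:slice} is at least
\[
\sum_jq_j\Big(\frac{v_jw}{w'}+(k-1)\big(\omega_{k-1}\kappa_j^{k-1}p_j'\big)^{1/(k-1)}\Big)\geq k\sum_jq_j\big(\lambda^{-2}\omega_kp_j\big)^{1/k},
\]
by AM--GM and \eqref{eq:product}.
\end{proof}

\subsection{The invariant weight}
Let $X\to M$ be as in Theorem~\ref{theo:balls}, with deck group $\Gamma$. We identify functions on $M$ with $\Gamma$-invariant functions on $X$. For a compactly supported function $q$ on $X$, let $\langle q\rangle$ be the sum of its $\Gamma$-translates.

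\begin{prop}\label{prop:sobolev}
There is $m\in L^{1+1/n}(M)$ with $m\geq0$ and $\int_Mm=1$ such that every compactly supported Lipschitz function $q\geq0$ on $X$ satisfies
\begin{equation}\label{eq:sobolev}
\Big(\int_Xqm\Big)^{1/n}\int_X|\nabla q|\,m\geq c_n\int_X(qm)^{1+1/n}.
\end{equation}
\end{prop}

\begin{proof}
Let $\mathcal Q$ be the set of nonnegative $q\in C_c^\infty(X)$ with $\langle q\rangle>0$ everywhere. Let $\mathcal P$ be the set of probability densities in $L^{1+1/n}(M)$. For $q\in\mathcal Q$ and $m\in\mathcal P$ put
\[
\mathcal D_q(m)=\int_X|\nabla q|\,m-c_n\Big(\int_Xqm\Big)^{-1/n}\int_X(qm)^{1+1/n}.
\]
This is homogeneous of degree one in $q$ and continuous in $m$. It is concave in $m$, because $(t,F)\mapsto t\int(F/t)^{1+1/n}$ is convex for $t>0$, $F\ge0$. Fix $q_1,\dots,q_N\in\mathcal Q$ and write $W=\sum_j\langle|\nabla q_j|\rangle$ and $Q_j=\langle q_j^{1+1/n}\rangle$.

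\emph{Step 1.} We claim that for every continuous $w>0$ on $M$ there is a point of $M$ at which
\begin{equation}\label{eq:periodic}
W\geq c_n\sum_jQ_j\,w^{1/n}\Big(\int_Xq_jw\Big)^{-1/n}.
\end{equation}
By homogeneity we may assume $\sum\langle q_j\rangle\leq1$. Let $F\colon X\to\RR^n$ be proper, with bounded differential and nonzero degree. Apply Proposition~\ref{prop:slice} with $b=\varepsilon F$ and with the finitely many translates of the $q_j$ whose supports meet $b^{-1}([-2,2]^n)$. This gives \eqref{eq:periodic} at some point, up to an error $O(\varepsilon)$. Now let $\varepsilon\to0$ and use the compactness of $M$.

\emph{Step 2.} We claim that for every $\delta>0$ there is $m\in\mathcal P$ with $\sum_j\mathcal D_{q_j}(m)\geq-\delta$. For $a\in(0,\infty)^N$ define a positive continuous function $w_a$ on $M$ and a vector $\hat a$ by
\[
c_n\sum_jQ_j\,(w_a/a_j)^{1/n}=W+\delta,\qquad\hat a_j=\int_Xq_jw_a .
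\]
The functions $\langle q_j\rangle$ are bounded between positive constants, so $\hat a_i\leq L\hat a_j$ for a constant $L$ independent of $a$. Apply Brouwer's theorem to $a\mapsto\hat a/\sum_j\hat a_j$ on the compact convex set $\{\sum a_j=1,\ 0\le a_i\leq La_j\text{ for all }i,j\}$. We get $a$ with $\hat a=\Lambda a$ for some $\Lambda>0$. For $w=w_a$, the right side of \eqref{eq:periodic} equals $\Lambda^{-1/n}(W+\delta)$ everywhere. Step 1 forces $\Lambda>1$, so this right side is at most $W+\delta$ everywhere. Integrating against $m=w_a/\int_Mw_a$ proves the claim.

\emph{Step 3.} We claim that for every $\delta>0$ there is $m\in\mathcal P$ with $\mathcal D_{q_j}(m)>-\delta$ for all $j$. Otherwise the convex set
\[
\{z\in\RR^N:\text{there is }m\in\mathcal P\text{ with }z_j\leq\mathcal D_{q_j}(m)\text{ for all }j\}
\]
is disjoint from $(-\delta,\infty)^N$. Separating the two sets gives $t_j\geq0$ with $\sum t_j=1$ and $\sum t_j\mathcal D_{q_j}\leq-\delta$ on $\mathcal P$. This contradicts Step 2, applied with $\delta/2$ to the nonzero functions $t_jq_j$.

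For $q\in\mathcal Q$ and $\delta>0$, the set $\{m\in\mathcal P:\mathcal D_q(m)\geq-\delta\}$ is closed and convex. It is bounded in $L^{1+1/n}$, since $\langle q^{1+1/n}\rangle$ has a positive minimum. Hence it is weakly compact. By Step 3 these sets have the finite intersection property, so some $m$ lies in all of them. This proves \eqref{eq:sobolev} for $q\in\mathcal Q$. The general case follows by mollifying $q$, adding a small multiple of a fixed element of $\mathcal Q$, and using dominated convergence.
\end{proof}

\subsection{The shrinking domains}
Fix $m$ as in Proposition~\ref{prop:sobolev} and fix $r>0$. Let $\rho>0$ be such that every ball of radius $r$ in $X$ has volume at most $V=\omega_n\rho^n$. Put
\[
\gamma=\frac n{n+1},\qquad\beta=\frac1{n\gamma}=\frac{n+1}{n^2},\qquad A_*(y)=\int_{B(y,r)}m .
\]
The function $A_*$ is bounded. We will often use that, for $F\geq0$ on $X\times X$ invariant under the diagonal action of $\Gamma$,
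\begin{equation}\label{eq:swap}
\int_M\int_XF(x,y)\,dx\,dy=\int_M\int_XF(y,x)\,dx\,dy .
\end{equation}

Let $\varepsilon>0$. Define $\chi(s)=\sin^2(\pi s/2\varepsilon)$ on $[0,\varepsilon]$, and extend it by $0$ on the left and by $1$ on the right. Then $\chi$ is $C^1$ and nondecreasing, and
\begin{equation}\label{eq:chi}
\chi^{1+1/n}\geq\chi^2\geq\chi-\varepsilon\chi'.
\end{equation}
Let $h(A)=(A+\varepsilon)^\gamma$. We define radii $\sigma(y,t)$, for $y\in M$ and $t\geq0$, by
\begin{equation}\label{eq:flow}
\partial_t\sigma=-h(A),\qquad\sigma(\cdot,0)=r,
\end{equation}
where, suppressing $t$,
\[
\varphi(x,y)=\frac{\sigma(x)+\sigma(y)}2-d(x,y),\qquad A(y)=\int_X\chi(\varphi(x,y))\,m(x)\,dx .
\]
This is an ordinary differential equation in $C(M)$ with locally Lipschitz right side. Along a solution $\sigma$ decreases, so $A$ is nonincreasing in $t$ and $0\leq A\leq A_*$. In particular the solution exists for all $t\ge0$. One should think of $\{\varphi(x,\cdot)>0\}\subset B(x,r)$ as a domain around $x$ with weighted volume $A(x)$.

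The function $\sigma$ is $C^1$ in $y$. Indeed, for every $y$, the function $d(x,\cdot)$ is smooth near $y$ for almost every $x$. So by dominated convergence
\[
(y,s,t)\mapsto\int_X\chi\Big(\frac{\sigma(x,t)+s}2-d(x,y)\Big)m(x)\,dx
\]
has continuous derivatives in $y$ and $s$. Thus $\sigma(y,\cdot)$ solves a scalar equation depending in a $C^1$ way on the parameter $y$, and we may differentiate \eqref{eq:flow} in $y$. Put
\[
S(y)=\int_X\chi'(\varphi(x,y))\,m(x)\,dx,\qquad P(y)=\int_X\chi'(\varphi(x,y))\,|\nabla_y\varphi(x,y)|\,m(x)\,dx .
\]
The first lemma says that varying the radii costs no perimeter on average.

\begin{lemm}\label{lemm:gradient}
We have $|\nabla\sigma|\leq2$. Moreover $\int_0^TP\,dt\leq\int_0^TS\,dt$ at every point of $M$, for every $T>0$.
\end{lemm}

\begin{proof}
Fix $y$. Let $\xi=\frac12\nabla\sigma(y)$ and $\zeta=\int_X\chi'(\varphi)\,\nabla_yd(x,y)\,m(x)\,dx$. Then $|\zeta|\leq S$, $\nabla_y\varphi=\xi-\nabla_yd$ and $\nabla A=S\xi-\zeta$. By \eqref{eq:flow},
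\[
\partial_t|\xi|^2=-h'(A)\,\big(S|\xi|^2-\zeta\cdot\xi\big).
\]
The right side is nonpositive when $|\xi|\geq1$, and $\xi=0$ at $t=0$. Hence $|\xi|\leq1$.

Next, $|\nabla_y\varphi|\leq\frac12(1+|\nabla_y\varphi|^2)$ and $|\nabla_yd|=1$ give
\[
P\leq S+\tfrac12S|\xi|^2-\zeta\cdot\xi\leq S-\frac{\partial_t|\xi|^2}{h'(A)}.
\]
Since $h$ is concave and $A$ is nonincreasing, $1/h'(A)$ is positive and nonincreasing in $t$. Integration by parts, with $\xi=0$ at $t=0$, shows that $\int_0^T\partial_t|\xi|^2/h'(A)\,dt\geq0$.
\end{proof}

Write $h_x=h(A(x))$. Differentiating the definition of $A$ in time gives
\begin{equation}\label{eq:Adot}
-\partial_tA(y)=\int_X\chi'(\varphi(x,y))\,\frac{h_x+h_y}2\,m(x)\,dx\geq\frac12h_yS(y).
\end{equation}
We also have, pointwise,
\begin{equation}\label{eq:telescope}
\int_0^T\frac{-\partial_tA}{h(A)}\,dt\leq\int_0^{A_*}s^{-\gamma}\,ds=(n+1)A_*^{1/(n+1)}.
\end{equation}

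\begin{lemm}\label{lemm:upper}
For every $T>0$,
\[
\int_0^T\int_MP\,m\,dt\leq(n+1)\int_MA_*^{1/(n+1)}m .
\]
\end{lemm}

\begin{proof}
By \eqref{eq:Adot}, \eqref{eq:swap} and the symmetry of $\varphi$,
\[
\int_M\frac{-\partial_tA}{h(A)}\,m=\int_M\int_X\chi'(\varphi)\,\frac14\Big(2+\frac{h_x}{h_y}+\frac{h_y}{h_x}\Big)m(x)m(y)\,dx\,dy\geq\int_MS\,m .
\]
Now integrate in $t$ and use \eqref{eq:telescope} and Lemma~\ref{lemm:gradient}.
\end{proof}

For $x\in X$ let $q_x=\chi(\varphi(x,\cdot))$. This is a Lipschitz function which vanishes outside $B(x,r)$, and $\int_Xq_xm=A(x)$.

\begin{lemm}\label{lemm:decay}
Let $K=4\beta\rho$. Then $A^\gamma\leq K/t$ everywhere, for all $t>0$.
\end{lemm}

\begin{proof}
H\"older's inequality gives $\int_X(q_xm)^{1+1/n}\geq A(x)^{1+1/n}V^{-1/n}$. By Lemma~\ref{lemm:gradient} we have $|\nabla_y\varphi|\leq2$. Hence \eqref{eq:sobolev} yields
\[
2S(x)\geq\int_X|\nabla q_x|\,m\geq c_nV^{-1/n}A(x)=\frac n\rho A(x).
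\]
By \eqref{eq:Adot}, $-\partial_tA\geq\frac n{4\rho}A^{1+\gamma}$. So $\partial_t(A^{-\gamma})\geq1/K$ as long as $A>0$, and the lemma follows.
\end{proof}

\subsection{The proof of Theorem~\ref{theo:balls}}
Apply \eqref{eq:sobolev} to $q_x$ once more, now with the bound $A(x)^{1/n}\leq(K/t)^\beta$ from Lemma~\ref{lemm:decay}:
\[
\int_X|\nabla q_x|\,m\geq c_n(t/K)^\beta\int_X\chi(\varphi(x,y))^{1+1/n}\,m(y)^{1+1/n}\,dy .
\]
Multiply by $m(x)$ and integrate over $x\in M$. By \eqref{eq:swap} and \eqref{eq:chi},
\[
\int_MP\,m\geq c_n(t/K)^\beta\int_M(A-\varepsilon S)\,m^{1+1/n}.
\]
By \eqref{eq:Adot} and \eqref{eq:telescope}, $\int_0^TS\,dt$ is bounded independently of $y$ and $\varepsilon$. So Lemma~\ref{lemm:upper} gives, for fixed $T$,
\begin{equation}\label{eq:main}
(n+1)\int_MA_*^{1/(n+1)}m\geq c_nK^{-\beta}\int_M\Big(\int_0^Tt^\beta A\,dt\Big)m^{1+1/n}-O(\varepsilon).
\end{equation}

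We first show that nearly all of the radius is used up by a time $T$ independent of $\varepsilon$. Fix $\eta\in(0,r/2)$. Let $\mu_0$ be the infimum of $\int_{B(y,\eta/4)}m$ over $y$ in the support of $m$, which is positive by compactness. Put $T=r\mu_0^{-\gamma}$, and assume $\varepsilon\leq\eta/2$ and $\varepsilon^\gamma T\leq\eta$. Let $y$ be in the support of $m$. By Lemma~\ref{lemm:gradient}, $\varphi(x,y)\geq\sigma(y)-2d(x,y)$, so $A(y)\geq\mu_0$ as long as $\sigma(y)\geq\eta$. It follows from \eqref{eq:flow} that $\sigma(y,T)<\eta$. Since $h(A)\leq A^\gamma+\varepsilon^\gamma$, at the point $y$ we get
\begin{equation}\label{eq:budget}
\int_0^TA^\gamma\,dt\geq r'\coloneqq r-2\eta .
\end{equation}

Next we bound the inner integral in \eqref{eq:main} at such a point. Let $f=A^\gamma$ on $[0,T]$ and $f=0$ on $(T,\infty)$. We compare $f$ with
\[
f_*(t)=A_*^\gamma\min\big\{1,(t_1/t)^{1+1/n}\big\},\qquad t_1=\frac{r'}{(n+1)A_*^\gamma}.
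\]
Then $\int_0^\infty f_*=r'\leq\int_0^\infty f$ by \eqref{eq:budget}. Also $f\leq f_*$ on $[0,t_1]$, and $t^\beta f_*^{1/n}=A_*^{\gamma/n}\min\{t,t_1\}^\beta$. By convexity,
\[
t^\beta\big(f^{1+1/n}-f_*^{1+1/n}\big)\geq\tfrac{n+1}n\,t^\beta f_*^{1/n}(f-f_*)\geq\tfrac{n+1}n\,A_*^{\gamma/n}t_1^\beta\,(f-f_*).
\]
The right side has nonnegative integral. Therefore
\[
\int_0^Tt^\beta A\,dt\geq\int_0^\infty t^\beta f_*^{1+1/n}\,dt=A_*t_1^{1+\beta}\Big(\frac1{1+\beta}+n\Big)=\frac{(n+1)^{1-\beta}}{n(1+\beta)}\,(r')^{1+\beta}A_*^{-\frac1{n(n+1)}}.
\]
Insert this in \eqref{eq:main}, and let $\varepsilon\to0$ and then $\eta\to0$. With $p=1+\frac1{n+1}$ and $z=A_*/m$ on $\{m>0\}$, the result is
\begin{equation}\label{eq:z}
\int_{\{m>0\}}z^{\frac1{n+1}}\,m^p\geq\frac{\omega_n^{1/n}\,r^{1+\beta}}{(1+\beta)\,((n+1)K)^\beta}\int_{\{m>0\}}z^{-\frac1{n(n+1)}}\,m^p .
\end{equation}

Young's inequality $m(x)m(y)^{p-1}\leq\frac1pm(x)^p+\frac{p-1}pm(y)^p$ and \eqref{eq:swap} give
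\[
\int_{\{m>0\}}z\,m^p=\int_M\int_{B(y,r)}m(x)\,m(y)^{p-1}\,dx\,dy\leq V\int_Mm^p .
\]
So $z$ has mean at most $V$ for the probability measure proportional to $m^p$. By Jensen's inequality, the mean of $z^{1/(n+1)}$ is at most $V^{1/(n+1)}$, and the mean of $z^{-1/(n(n+1))}$ is at least $V^{-1/(n(n+1))}$. Since $V^{1/n}=\omega_n^{1/n}\rho$, \eqref{eq:z} becomes
\[
r^{1+\beta}\leq(1+\beta)\,((n+1)K)^\beta\rho .
\]
We have $(n+1)K=(2+2/n)^2\rho$. Taking logarithms,
\begin{equation}\label{eq:final}
\log\frac{\omega_nr^n}V\leq\frac{n^2+n}{n^2+n+1}\Big(\frac{\log(1+\beta)}\beta+2\log\Big(2+\frac2n\Big)\Big).
\end{equation}
For $n\geq8$ the right side is at most $1+2\log\frac94<2.63$. For $n=2,\dots,7$ it equals, to three decimals, $2.523$, $2.574$, $2.574$, $2.562$, $2.548$ and $2.534$. Since $\log14>2.63$, the theorem follows. \qed

\begin{rema}\label{rema:three}
The right side of \eqref{eq:final} tends to $\log(4e)$ as $n\to\infty$. In low dimensions Lemma~\ref{lemm:decay} can be improved. If $A(x,t)>0$, then $\sigma(x,t)>0$, because $\varphi(x,\cdot)\leq\sigma(x)$ by Lemma~\ref{lemm:gradient}. Using $\partial_t(A^{-\gamma})\geq1/K$, we get
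\[
r\geq\int_0^tA(x,s)^\gamma\,ds\geq\int_0^t\frac{ds}{A(x,t)^{-\gamma}-(t-s)/K}=-K\log\Big(1-\frac{tA(x,t)^\gamma}K\Big).
\]
So $K$ may be replaced by $K(1-e^{-r/K})$ in the proof above. Suppose that $n=3$ and that $\rho=10^{-1/3}r$ is admissible. Then $1-e^{-r/K}<0.71$, and \eqref{eq:final} becomes $\log10\leq2.58+\frac{12}{13}\log0.71<2.27$, which is false. Thus the constant $\frac1{10}$ holds for $n=3$.
\end{rema}

\subsection{The proof of Theorem~\ref{theo:gauss}}
Let $Z$ be the left side of \eqref{eq:gauss}. It is finite, since balls in $X$ grow at most exponentially. The Riemannian product $X^N$ is a hyper-Euclidean regular cover of $M^N$, of dimension $k=nN$. Put $R^2=2k\tau$. By Theorem~\ref{theo:balls} there is a point $(x_1,\dots,x_N)\in X^N$ whose ball $B$ of radius $R$ satisfies
\[
\frac{\omega_kR^k}{14}\leq\Vol(B)\leq e^{R^2/4\tau}\prod_{i=1}^N\int_Xe^{-d(x_i,y)^2/4\tau}\,dy\leq e^{k/2}Z^N .
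\]
By Stirling's formula, $\omega_kR^ke^{-k/2}\sim(4\pi\tau)^{k/2}/\sqrt{\pi k}$ as $k\to\infty$. Taking $N$-th roots and letting $N\to\infty$ gives $Z\geq(4\pi\tau)^{n/2}$. \qed

\subsection{The proof of Theorem~\ref{theo:conformal}}
We use the star-shaped domains and the invariant measure of \cite{CV}, with Jensen's inequality in place of the reversal argument. Let $\sn t=t$ in the flat case and $\sn t=\sinh t$ in the hyperbolic case. Let $U$ be the pullback of $u$ to the $g_0$-unit tangent bundle. Let $\Psi_s$ be the flow generated by $U^{-1}$ times the geodesic vector field of $g_0$, so that its orbits project to $g_0$-geodesics traversed at unit $g$-speed. By Liouville's theorem, $\Psi_s$ preserves the probability measure proportional to $U$ times the Liouville measure. Write $\mathbb E$ for integration against this measure, and put
\[
T_s=\int_0^s\frac{dt}{U\circ\Psi_t}.
\]

The $g_0$-geodesic segments of $g$-length $r$ issuing from a point of $\tilde M$ lie in the $\tilde g$-ball of radius $r$ around that point. Compute the volume of their union in $g_0$-polar coordinates and average over the point. This gives
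\begin{equation}\label{eq:star}
\max_{x\in\tilde M}\Vol_{\tilde g}(B_{\tilde g}(x,r))\geq n\omega_n\int_0^r\mathbb E\big[\big((U\circ\Psi_s)\sn T_s\big)^{n-1}\big]\,ds .
\end{equation}
By concavity of the logarithm, $\log T_s\geq\log s-\frac1s\int_0^s\log(U\circ\Psi_t)\,dt$. Invariance of the measure then gives
\begin{equation}\label{eq:logs}
\mathbb E\log\big((U\circ\Psi_s)\,T_s\big)\geq\log s .
\end{equation}
Let $\ell(t)=\log(\sn t/t)$, which is zero in the flat case. In the hyperbolic case $\ell$ is strictly increasing, and it is convex since $\ell''=t^{-2}-\sinh^{-2}t>0$. In that case H\"older's inequality and the volume assumption give $\int_Mu\,d\!\Vol_{g_0}\leq\Vol_{g_0}(M)$, so
\[
\mathbb E\,T_s=s\,\frac{\Vol_{g_0}(M)}{\int_Mu\,d\!\Vol_{g_0}}\geq s .
\]
In both cases, therefore, $\mathbb E\,\ell(T_s)\geq\ell(s)$. Adding this to \eqref{eq:logs} and using Jensen's inequality, we see that the integrand in \eqref{eq:star} is at least $\sn^{n-1}s$. This proves the volume bound.

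If equality holds, then \eqref{eq:logs} is an equality for all $s\in(0,r)$. So $U$ is constant along the orbits of $\Psi$, and $u$ is constant. In the hyperbolic case we then have $\ell(s/u)=\ell(s)$, so $u\equiv1$. The converse is clear. \qed

\begin{thebibliography}{99}

\bibitem{BCG} G. Besson, G. Courtois and S. Gallot, \emph{Entropies et rigidit\'es des espaces localement sym\'etriques de courbure strictement n\'egative}, Geom. Funct. Anal. \textbf{5} (1995), 731--799.

\bibitem{BI} D. Burago and S. Ivanov, \emph{On asymptotic volume of tori}, Geom. Funct. Anal. \textbf{5} (1995), 800--808.

\bibitem{CV} O. Chodosh and N. Vikman, \emph{Macroscopic scalar curvature bounds on surfaces}, arXiv:2609.00186.

\bibitem{CIL} M. G. Crandall, H. Ishii and P.-L. Lions, \emph{User's guide to viscosity solutions of second order partial differential equations}, Bull. Amer. Math. Soc. \textbf{27} (1992), 1--67.

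\bibitem{EO} S. Esedo\=glu and F. Otto, \emph{Threshold dynamics for networks with arbitrary surface tensions}, Comm. Pure Appl. Math. \textbf{68} (2015), 808--864.

\bibitem{Gromov1986} M. Gromov, \emph{Large Riemannian manifolds}, Curvature and topology of Riemannian manifolds (Katata, 1985), Lecture Notes in Math. 1201, Springer, 1986, 108--121.

\bibitem{GL} M. Gromov and H. B. Lawson, \emph{Spin and scalar curvature in the presence of a fundamental group. I}, Ann. of Math. \textbf{111} (1980), 209--230.

\bibitem{Guth2010} L. Guth, \emph{Metaphors in systolic geometry}, Proceedings of the International Congress of Mathematicians 2010, Vol. II, 745--768.

\bibitem{Guth2010a} L. Guth, \emph{Systolic inequalities and minimal hypersurfaces}, Geom. Funct. Anal. \textbf{19} (2010), 1688--1692.

\bibitem{Guth2011} L. Guth, \emph{Volumes of balls in large Riemannian manifolds}, Ann. of Math. \textbf{173} (2011), 51--76.

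\bibitem{KS} S. Karam and S. Sabourau, \emph{Macroscopic scalar curvature bounds on graphs}, arXiv:2611.03277.

\bibitem{MS} V. D. Milman and G. Schechtman, \emph{Asymptotic theory of finite dimensional normed spaces}, with an appendix by M. Gromov, Lecture Notes in Math. 1200, Springer, 1986.

\bibitem{Nab} A. Nabutovsky, \emph{Linear bounds for constants in Gromov's systolic inequality and related results}, Geom. Topol. \textbf{26} (2022), 3123--3142.

\bibitem{Pap} P. Papasoglu, \emph{Uryson width and volume}, Geom. Funct. Anal. \textbf{30} (2020), 574--587.

\bibitem{SY} R. Schoen and S.-T. Yau, \emph{On the structure of manifolds with positive scalar curvature}, Manuscripta Math. \textbf{28} (1979), 159--183.

\bibitem{Zhang} H. Zhang, \emph{Uniform comparison of hyperbolic ball volumes on the universal cover}, arXiv:2607.10424.

\end{thebibliography}

\end{document}
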